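# Diffusion generated motion by mean curvature in arbitrary codimension: convergence past singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Merriman–Bence–Osher scheme computes the mean curvature flow of hypersurfaces, and its circle-valued variant treats codimension two. We introduce a scheme for submanifolds of every dimension and codimension. A time step consists of finitely many convolutions with the heat kernel and a pointwise minimization. Assuming only a bound on the initial energy, we prove that the scheme converges globally in time to a rectifiable Brakke flow. This flow dominates a family of integral cycles that is Hölder continuous in time. For well-prepared data it is the classical flow, with multiplicity one, as long as the latter exists. The proof combines a scale-invariant energy, a barrier that is lowered in time, and a monotonicity estimate that holds on average over the centers.

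## 1. Introduction

### 1.1 Motivation

A diffusion generated scheme moves a submanifold without parametrizing it. The submanifold is encoded in a function on the ambient space, and each step is a convolution with the heat kernel $G_h$ followed by a pointwise operation. Topological changes then need no special treatment.

For hypersurfaces this is the scheme of Merriman, Bence and Osher [23], whose convergence past singularities follows from the comparison principle [6, 12]. For codimension two, Ruuth, Merriman, Xin and Osher [27] proposed to diffuse an $\mathbb S^1$-valued function and normalize it. Laux and Yip [21] proved that the energy of this scheme stays bounded away from the filament, as long as the filament evolves smoothly.

This leaves two questions. Is there such a scheme in codimension $k\ge3$? Does it still compute mean curvature flow after the first singularity, the situation such methods are designed for?

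Diffusing and normalizing an $\mathbb S^{k-1}$-valued function is not the answer. That scheme dissipates an approximate Dirichlet energy. For $k\geq 3$ the defect $x/|x|$ has locally finite Dirichlet energy, so the energy does not concentrate on the defect. However, both schemes above can be written as
$$u^{n+1}(x)\in\operatorname*{argmin}_{|a|=1}\ \big(G_h*|a-u^n|^2\big)(x).$$
We keep this form and change the cost $|a-b|^2$ and the set of admissible values. For the resulting scheme we answer both questions affirmatively, in all dimensions and codimensions.

### 1.2 Idea of proof

Our state $u$ takes values in $\mathbb R^{k+1}\setminus\{0\}$. Its direction wraps each normal $k$-plane around $\mathbb S^k$, and its length sets the width of the core of the defect. In ambient dimension $d$ the energy behaves like
$$\int\big(|\nabla u|^2+W(u)+\varepsilon|u|^{-2}\big)^{p/2}dx,\qquad p>2d .$$
The large exponent makes $u$ continuous, and the barrier $\varepsilon|u|^{-2}$ keeps it away from the origin. Hence defects cannot unwind. Three observations lead to the limit.

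First, we test the minimality of each step with a transported copy of an earlier state. A shifted Gaussian is an explicit multiple of the original one, and this yields a dual form of Brakke's inequality.

Second, the trace of the stress tensor must be at least $d-k$ times the energy density. For the Allen–Cahn equation such an inequality comes from a maximum principle [14], which we lack. Instead we choose $W$ so that the energy on $\mathbb R^k$, without the barrier, is invariant under $u\mapsto s^{1-k/p}u(\cdot/s)$. Varying the length of $u$ then gives the trace inequality up to two errors, a flux term and the barrier energy. To control the latter we lower $\varepsilon$ in time. This releases energy at a rate $|\log\varepsilon|$ times the barrier energy, which is therefore $O(1/|\log\varepsilon|)$. That is just enough, because $O(|\log\varepsilon|)$ dyadic scales lie between the core width and the macroscopic scale.

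Third, at a single scale the flux term can be as large as the energy, so we have no monotonicity formula. We show that the flux is summable over all scales after averaging over the center. This gives positive density of the limit, and rectifiability follows.

### 1.3 Related work

Global convergence of diffuse models to Brakke flows [9] is known in codimension one by Ilmanen [14], and for a multiphase system by Laux and Takasao [20]. In codimension two it was proved by Bethuel, Orlandi and Smets [8] for the Ginzburg–Landau equation, following Ambrosio and Soner [5], and by Parise, Pigati and Stern [25] for the self-dual $U(1)$-Higgs equations. For multiphase thresholding, Laux and Otto [19] obtained Brakke's inequality assuming convergence of the energies.

In arbitrary codimension the closest result is that of Jerrard and Soner [17]. They showed that the energy of a quasilinear Ginzburg–Landau system concentrates on the mean curvature flow while that flow is smooth. To our knowledge, no diffuse approximation has been shown to converge to a rectifiable Brakke flow past singularities when $k\ge3$. The existence of such flows is not new: it follows from Brakke's construction [9] and from elliptic regularization [15]. See [10] for a recent Lagrangian approximation.

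Several ideas below are borrowed.

- The variational view of thresholding and the chaining argument in Lemma 2.6 come from Esedoğlu and Otto [11], and the localization from [19, 21].
- The form of our energy, and the weighted mobility it induces, resemble [17] and [13]. Pointwise $p$-means are known to approximate normalized $p$-Laplacians [16].
- Lowering $\varepsilon$ is a dynamic version of Struwe's monotonicity trick [29], as used for entropy conditions in [18, 26].
- The amplitude variation is familiar from supercritical equations [24], and the sharp lower bound for the energy is of Belavin–Polyakov type [7].
- Generalized varifolds and the blow-up argument in §3.3 are from [5]. The fiber argument follows [2, 3]. The squared distance function is used as in [4, 21, 22].

### 1.4 Structure of the paper

Section 2 contains the algorithm, the main results and the statements of all auxiliary results. Section 3 contains the proofs. The appendix constructs initial conditions.

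## 2. Mean curvature flow in codimension $k$

Fix integers $1\le k<d$, an even integer $p>2d$ and a time $T<\infty$. Put
$$m=d-k,\qquad \beta=\frac{k}{p-k}\in(0,1).$$
We work on the torus $\mathbb T^d=\mathbb R^d/\mathbb Z^d$. The north pole of $\mathbb S^k\subset\mathbb R^{k+1}$ is $\mathsf N$, and $\hat a=a/|a|$. We write $\sigma=\sqrt{2h}$ and let $Z$ be a standard Gaussian vector in $\mathbb R^d$, so that $(G_h*f)(x)=\mathbb E f(x+\sigma Z)$.

**Definition 2.1.** Finite measures $(\mu_t)_{t\in[0,T]}$ form a *rectifiable Brakke flow* if the following hold. For a.e. $t$, $\mu_t$ is the weight of a rectifiable $m$-varifold whose generalized mean curvature $H$ is normal to its tangent planes. Moreover $H\in L^2(d\mu_t\,dt)$, and for all $t_1<t_2$ and nonnegative $\phi\in C^1(\mathbb T^d\times[0,T])$,
$$\int\phi\,d\mu_t\Big|_{t_1}^{t_2}\le\int_{t_1}^{t_2}\!\!\int\big(\partial_t\phi+H\cdot\nabla\phi-\phi|H|^2\big)\,d\mu_t\,dt. \tag{2.1}$$

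### 2.1 Main result

Given parameters $\varepsilon_0\in(0,1)$ and $\Lambda\ge1$, set
$$\lambda=\varepsilon_0^{1/4},\qquad \varepsilon_{n+1}=\varepsilon_n^{1+\Lambda h},\qquad \mathcal B=\{a\in\mathbb R^{k+1}:0<|a|\le\lambda\}.$$
The potential and the cost are
$$W(a)=|a|^{-2\beta}|\hat a-\mathsf N|^4,\qquad W_n(a)=W(a)+\varepsilon_n|a|^{-2},$$
$$Q_n(a,b)=\frac{|a-b|^2}{\sigma^2}+W_n(a)+W_n(b),\qquad c_n=Q_n^{p/2}.$$

**Algorithm 2.2.** Given $u^n:\mathbb T^d\to\mathcal B$, obtain $u^{n+1}$ as follows.

1. Diffusion: compute $F_n(x,a)=\big(G_h*c_n(a,u^n)\big)(x)$.
2. Projection: let $u^{n+1}(x)$ be a minimizer of $F_n(x,\cdot)$ over $\mathcal B$.

The cost is a polynomial of degree $p/2$ in $(b,|b|^2+\sigma^2W_n(b))$, with coefficients depending on $a$. So the first step consists of a fixed number of scalar convolutions. Minimizers exist because $F_n(x,a)\to\infty$ as $a\to0$, and any Borel selection is allowed.

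The energy density and the energy are $e_n(x)=F_n(x,u^{n+1}(x))$ and $E_n=\int e_n\,dx$. With $Z'$ a standard Gaussian in $\mathbb R^k$, the surface tension is
$$\tau=c_*2^{\frac{p-k}2}\int_{\mathbb S^k}|a-\mathsf N|^{2(p-k)}d\mathcal H^k,\qquad c_*=\min_{s>0}s^{-k}\,\mathbb E\big(s^2|Z'|^2+1\big)^{p/2}. \tag{2.2}$$

To locate the defect, let $\Pi:\mathbb R^k\to\mathbb S^k\setminus\{\mathsf N\}$ be the inverse stereographic projection and $\pi(a)=\Pi^{-1}(\hat a)$. Fix a smooth, compactly supported $k$-form $\alpha$ on $\mathbb R^k$ with integral one. The *Jacobian* of a map $v$ is the $m$-current
$$J[v](\omega)=\int\omega\wedge(\pi\circ v)^*\alpha .$$
Let $\rho_R$ be a standard mollifier of radius $R=\sqrt\sigma$. For $t\in[nh,(n+1)h)$ we put
$$v_n=\rho_R*\frac{u^n+u^{n+1}}2,\qquad \mu^h_t=\tau^{-1}e_n\,dx,\qquad J^h_t=J[v_n].$$

**Theorem 2.3.** *There are $\gamma,\theta_0>0$, depending only on $d,k,p$, with the following property. Let $h\to0$, and let $\varepsilon_0=\varepsilon_0(h)\to0$ and $\Lambda=\Lambda(h)$ satisfy*
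$$1\le\Lambda\le\frac{\log|\log\varepsilon_0|}{T+1},\qquad \varepsilon_0^{\exp(\Lambda(T+1))}\ge h^\gamma. \tag{2.3}$$
*Let the initial data $u^0=u^0_h\in W^{1,p}(\mathbb T^d;\mathcal B)$ satisfy*
$$\int\mathbb E\big(|\nabla u^0Z|^2+2W_0(u^0)\big)^{p/2}dx\le M. \tag{2.4}$$
*Then, along a subsequence, $\mu^h_t\rightharpoonup\mu_t$ and $J^h_t\rightharpoonup J_t$ for every $t\in[0,T]$, and the following hold.*

1. *$(\mu_t)$ is a rectifiable Brakke flow. If $\Lambda\to\infty$, then for a.e. $t$ its density is at least $\theta_0$ at $\mu_t$-a.e. point.*
2. *Every $J_t$ is an integral $m$-cycle with $\|J_t\|\le\mu_t$. There is a constant $C_M$ such that*
$$|J_t(\omega)-J_s(\omega)|\le C_M\|d\omega\|_\infty|t-s|^{1/2}. \tag{2.5}$$

**Definition 2.4.** Let $\Gamma_0$ be a smooth closed oriented $m$-dimensional submanifold. Data satisfying (2.4) are *well-prepared* for $\Gamma_0$ if $J[u^0]\rightharpoonup[\![\Gamma_0]\!]$ and $\limsup E_0\le\tau\mathcal H^m(\Gamma_0)$.

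The appendix constructs such data whenever $\Gamma_0$ has trivial normal bundle. This covers all closed curves and all regular level sets.

**Theorem 2.5.** *Assume (2.3) and let the data be well-prepared for $\Gamma_0$. Suppose that the mean curvature flow $\Gamma_t$ is smooth and embedded on $[0,T']$, where $T'\le T$. Then, without passing to a subsequence,*
$$\mu^h_t\rightharpoonup\mathcal H^m\llcorner\Gamma_t\quad\text{and}\quad J^h_t\rightharpoonup[\![\Gamma_t]\!]\qquad\text{for all }t\in[0,T'].$$

### 2.2 Remarks about the main result

(1) Condition (2.3) admits the power law $\Lambda=1$, $\varepsilon_0=h^{\gamma\exp(-T-1)}$. The choice $\varepsilon_0=\exp(-|\log h|^{1/3})$, $\Lambda=\log\log|\log\varepsilon_0|$ works for every $T$. By a diagonal argument it gives a flow on $[0,\infty)$ with density at least $\theta_0$.

(2) Inequality (2.1) alone would allow the flow to disappear at once. The second part of Theorem 2.3 prevents this for the cycle $J_t$, as in Ilmanen's enhanced motions [15]. For example, if $J_0$ is nontrivial in real homology, then $\mu_t\neq0$ for all $t$.

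(3) We do not prove that $\mu_t$ has integer density after singularities, and we obtain no rate. The scheme also has more parameters than those of [23, 27] and does not reduce to them. Condition (2.3) makes $\sqrt h$ much smaller than the core width, as in a phase-field computation.

*Notation.* Constants $c,C>0$ depend only on $d,k,p$. Constants $C'$, and those hidden in $\lesssim$, may also depend on $M$, $T$ and $\alpha$. At step $n$ we write $K$ for any quantity $C'\varepsilon_n^{-C}$, and $\mathfrak r$ for any quantity $C'\varepsilon_n^{-C}h^{1/C}$.

Only finitely many of these occur, and (2.3) gives $\varepsilon_n\ge h^\gamma$ for $nh\le T+1$. We choose $\gamma$ so small that every $\mathfrak r$ tends to zero uniformly in $n$, and we always take $h$ small. With $\delta_n=1/(\Lambda|\log\varepsilon_n|)$, condition (2.3) also gives
$$h\le\lambda\le\delta_n\le\delta_0\to0,\qquad \varepsilon_n-\varepsilon_{n+1}\ge\frac{h\varepsilon_n}{2\delta_n}. \tag{2.6}$$
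The mean of a function over a ball $B$ is denoted by $\langle\cdot\rangle_B$.

### 2.3 Main propositions and lemmas

Fix a step $n$ and abbreviate $f=u^{n+1}$, $g=u^n$, $v=v_n$. Put
$$q(x,z)=\frac{g(x+\sigma z)-f(x)}\sigma,\qquad Q(x,z)=Q_n\big(f(x),g(x+\sigma z)\big),$$
$$\bar Q(x,z)=|\nabla v(x)z|^2+2W_n(v(x)).$$
Under $\mathbb E$ these are evaluated at $z=Z$. Thus $e_n=\mathbb EQ^{p/2}$. We define
$$S_n=\mathbb E\big[(Z\otimes Z-I)Q^{p/2}\big],\qquad \Sigma_n=e_nI-S_n,$$
and call $\Sigma_n$ the *stress tensor*. The same formulas with $\bar Q$ in place of $Q$ define $\bar e_n,\bar S_n,\bar\Sigma_n$. Since $\bar Q^{p/2}$ is convex in $z$, Gaussian integration by parts gives
$$\bar S_n\ge0,\qquad \operatorname{tr}\bar S_n=p\,\mathbb E\big[\bar Q^{p/2-1}|\nabla vZ|^2\big]\le p\,\bar e_n. \tag{2.7}$$
Finally, let
$$\tilde e_n(y)=\mathbb E\,c_n\big(g(y),f(y+\sigma Z)\big),\qquad D_n=\tilde e_n-e_{n+1},$$
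$$\nu_n=\big(1+\bar e_n+\tilde e_n+h^{-1}D_n\big)dx,\qquad b_n=\nu_n(\mathbb T^d).$$
The function $D_n$ is the dissipation density.

**Lemma 2.6 (A priori estimates).** *We have $D_n\ge0$, $\int D_n=E_n-E_{n+1}$ and $E_n\le E_0\lesssim1$. Furthermore, for all $x,y,z$ and $i,j\in\{n,n+1\}$,*
$$\int Q(x,z)^{p/2}dx\lesssim(1+|z|)^p, \tag{2.8}$$
$$|u^i(x)-u^j(y)|\lesssim(\sigma+|x-y|)^{1-d/p}, \tag{2.9}$$
$$|f|,|g|,|v|\ge1/K,\qquad \|\nabla v\|_{L^p}+R\|\nabla^2v\|_{L^p}\lesssim1. \tag{2.10}$$

For bounded fields $X,Y$, let $\delta E(X,Y)$ be the derivative of $\int\mathbb E\,c_n(f(x),g(x+\sigma Z))\,dx$ when $f$ is varied in direction $X$ and $g$ in direction $Y$.

**Lemma 2.7 (Dissipation and Euler–Lagrange inequality).** *At every point $y$,*
$$\frac{D_n}h\ge\frac c{\delta_n}\,\frac{\varepsilon_n}{|g|^2}\,\mathbb E\,Q_n\big(g(y),f(y+\sigma Z)\big)^{p/2-1}, \tag{2.11}$$
$$D_n\ge\frac ch\,W(g)^{p/2-1}|u^{n+2}-g|^2. \tag{2.12}$$
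*If $\phi\ge0$ is bounded, $|f+X|\le\lambda$, $|g+Y|\le\lambda$, and $|Y|\le s$ for a constant $s\ge\sigma^2$, then*
$$\delta E(\phi X,\phi Y)\ge-Cs\int\phi\,d\nu_n. \tag{2.13}$$

The next lemma allows us to pass from nonlocal to local quantities.

**Lemma 2.8 (Comparison with the local energy).** *For $\phi\ge0$,*
$$\int\phi\,\bar e_n\le\int\phi\,e_n+\mathfrak r\|\phi\|_{C^1}. \tag{2.14}$$
*In particular $\int\bar e_n\lesssim1$ and $h\sum_{nh\le T}b_n\lesssim1$. Let $\Psi(z,\xi,a,b)$ satisfy*
$$(1+|\xi|)|\nabla_\xi\Psi|+|\nabla_{a,b}\Psi|\le K(1+|z|)^2(1+|\xi|)^p$$
*on the annulus for $a,b$ given by (2.10). Then*
$$\int\mathbb E\,\big|\Psi(Z,q,f(x),g(x+\sigma Z))-\Psi(Z,\nabla vZ,v,v)\big|\,dx\le\mathfrak r\,b_n. \tag{2.15}$$
*In particular $\|e_n-\bar e_n\|_{L^1}+\|S_n-\bar S_n\|_{L^1}\le\mathfrak r\,b_n$.*

**Proposition 2.9 (Energy inequality).** *Let $\phi\ge0$ and the vector field $V$ be smooth. Then*
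$$\int\phi\,\frac{e_{n+1}-e_n}h\le\int\Big[\big(\nabla(\phi V)-\nabla^2\phi\big):\Sigma_n+\tfrac14\phi\,V\cdot S_nV\Big]+C_V\sigma\|\phi\|_{C^3}, \tag{2.16}$$
*where $C_V$ depends on $M$ and $\|V\|_{C^3}$. Furthermore,*
$$\Big|\int\bar\Sigma_n\nabla\phi\Big|\le C\int\phi\,d\nu_n+\mathfrak r\,b_n\|\phi\|_{C^3}. \tag{2.17}$$

The *core* is the set $\mathcal K_n=\{|\hat v-\mathsf N|\ge\frac12\}$. The following lemma is the trace inequality announced in §1.2. It also says that the core carries a fixed fraction of the energy.

**Lemma 2.10 (Equipartition).** *For smooth $\phi\ge0$,*
$$\int\phi\operatorname{tr}\bar\Sigma_n\ge m\int\phi\,\bar e_n-\mathcal R_n(\phi), \tag{2.18}$$
$$\int\phi\,\bar e_n\le C\int_{\mathcal K_n}\phi\,\bar e_n+\mathcal R_n(\phi), \tag{2.19}$$
*where*
$$\mathcal R_n(\phi)=C\delta_n\int\phi\,d\nu_n+C\int|\nabla\phi|\,|v|\,\bar e_n^{1-1/p}+\mathfrak r\,b_n\|\phi\|_{C^2}.$$

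Fix a smooth nonincreasing function $\zeta$ with $\zeta=1$ on $[0,\frac12]$ and $\zeta=0$ on $[1,\infty)$. Let
$$\bar\mu=\bar e_n\,dx,\qquad I(x,r)=\int\zeta(|y-x|/r)\,d\bar\mu(y).$$
We write $O_r$ for the closed $r$-neighborhood of a set $O$.

**Proposition 2.11 (Density estimate).** *There is $\eta=\eta(d,k,p)>0$ such that for $2\lambda\le r_1\le\frac1{10}$ and every open set $O$,*
$$\int_{O\cap\mathcal K_n}\log^+\frac{\eta\,r_1^m}{I(x,r_1)}\,d\bar\mu(x)\le C\bar\mu(O_{3r_1})+C\Big(r_1+\frac1\Lambda\Big)\nu_n(O_{r_1})+\mathfrak r\,b_n. \tag{2.20}$$

**Lemma 2.12 (Jacobians).**

1. *The masses of $J[v_n]$ are bounded, $J[v_0]-J[u^0]\rightharpoonup0$, and*
$$|J[v_i](\omega)-J[v_j](\omega)|\lesssim\|d\omega\|_\infty(|i-j|h)^{1/2}.$$
2. *Suppose that $J[v_n]\rightharpoonup J$ and $\bar e_n\,dx\rightharpoonup\tau\mu$ along a sequence $h\to0$, $n=n(h)$. Then $J$ is an integral cycle and $\|J\|\le\mu$.*

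## 3. Proofs of the lemmas and the main result

### 3.1 Proof of the lemmas and of the energy inequality

*Proof of Lemma 2.6.* The cost is symmetric and $c_{n+1}\le c_n$. The competitor $g(y)$ in the definition of $u^{n+2}(y)$ therefore gives $D_n\ge0$. Since $\int\tilde e_n=E_n$, we have $\int D_n=E_n-E_{n+1}$. The competitor $u^0(x)$ and (2.4) give $E_0\lesssim1$.

The function $\sqrt{Q_n}$ satisfies the triangle inequality. Hence $N(z)=\|\sqrt{Q(\cdot,z)}\|_{L^p}$ obeys
$$N(z_1-z_2+z_3)\le N(z_1)+N(z_2)+N(z_3).$$
Also $\mathbb EN(Z)^p=E_n$, so $\int_{B_3}N\lesssim1$. For $|z|\le1$, take $z_3=z-z_1+z_2$ and average over $z_1,z_2\in B_1$ to get $N(z)\lesssim1$. Iterating the inequality proves (2.8).

It follows that $\|u^i(\cdot+y)-u^j\|_{L^p}\lesssim\sigma+|y|$. Derivatives of a mollifier have mean zero. This yields the gradient bounds in (2.10), as well as $\|\nabla G_h*g\|_{L^p}\lesssim1$.

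For $|x'-x|\le\sigma$ we have $G_h(\cdot-x)\le CG_{2h}(\cdot-x')$. Averaging the inequality $e_n(x)\le F_n(x,f(x'))$ over these $x'$ gives
$$e_n(x)\le C\sigma^{-d}\,\mathbb EN(\sqrt2Z)^p\lesssim\sigma^{-d}.$$
Thus $\mathbb E|f(x)-g(x+\sigma Z)|\lesssim\sigma^{1-d/p}$ for every $x$. Morrey's inequality for $G_h*g$ now gives (2.9) for $i=j\ge1$. For $i=j=0$ apply Morrey's inequality to $u^0$. The mixed case then follows from the bound on $\mathbb E|f(x)-g(x+\sigma Z)|$.

Finally, $\int(\varepsilon_n|u|^{-2})^{p/2}\lesssim1$ for $u=f,g$. Restricting this integral to $B_r(x)$, with $r\ge\sigma$, and using (2.9), we get
$$|u(x)|\ge\tfrac1{C'}\sqrt{\varepsilon_n}\,r^{d/p}-C'r^{1-d/p}.$$
Since $p>2d$, we may choose $r^{1-2d/p}$ to be a small multiple of $\sqrt{\varepsilon_n}$. This gives $|u|\ge1/K$. The same bound holds for $v$, because $|v-f|+|v-g|\lesssim R^{1/2}$. ∎

*Proof of Lemma 2.7.* Fix $y$. We have $c_{n+1}\le Q_n^{p/2-1}Q_{n+1}$ and
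$$Q_{n+1}(b,a)\le Q_n(b,a)-(\varepsilon_n-\varepsilon_{n+1})|b|^{-2}.$$
The competitor $g(y)$ and (2.6) then give (2.11).

By (2.9) and (2.10), the point $u^{n+2}(y)$ lies in a ball of radius $1/K$ around $g(y)$ on which the first two derivatives of $W_n$ and $W_{n+1}$ are bounded by $K$. Note that $Q_{n+1}\ge c\varepsilon_n$ and $K\sigma\ll\sqrt{\varepsilon_n}$. So on this ball, for every $a\in\mathcal B$ and $i\in\{n,n+1\}$,
$$\sigma^{-2}I\le\nabla_b^2Q_i(b,a)\le3\sigma^{-2}I,\qquad \big|\nabla_b\sqrt{Q_i(b,a)}\big|\le2/\sigma. \tag{3.1}$$

Let $b_0=u^{n+2}(y)$ and $b_1=g(y)$, with midpoint $\bar b$. Write $F=F_{n+1}(y,\cdot)$. By minimality of $b_0$,
$$D_n(y)\ge F(b_1)-F(b_0)\ge F(b_1)+F(b_0)-2F(\bar b).$$
If $A$ is the mean of $Q_{n+1}(b_0,a)$ and $Q_{n+1}(b_1,a)$, then (3.1) gives
$$Q_{n+1}(\bar b,a)^{p/2}\le A^{p/2}-\frac{|b_1-b_0|^2}{8\sigma^2}A^{p/2-1}.$$
Convexity of $A\mapsto A^{p/2}$ and $A\ge W(b_1)/2$ yield (2.12).

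Now let $\tilde F(b)=\mathbb E\,c_n(b,f(y+\sigma Z))$. For all $b\in\mathcal B$ we have $\tilde F(b)\ge e_{n+1}(y)=\tilde F(g)-D_n$. Take $b=g+\sigma^2Y/s$, which is admissible and satisfies $|b-g|\le\sigma^2$. By (3.1), $Q_n$ changes by a bounded factor between $g$ and $b$, and $|\nabla_b^2c_n|\le C\sigma^{-2}Q_n^{p/2-1}$. Taylor's formula gives
$$-D_n\le\frac{\sigma^2}s\nabla\tilde F(g)\cdot Y+C\sigma^2(1+\tilde e_n).$$
On the other hand, $\nabla_aF_n(x,f(x))\cdot X(x)\ge0$ by minimality of $f(x)$. Multiply both inequalities by $\phi$ and integrate to obtain (2.13). ∎

For later use we record the explicit formula, in which $y=x+\sigma Z$:
$$\delta E(X,Y)=p\int\mathbb E\,Q^{\frac p2-1}\Big[q\cdot\frac{Y(y)-X(x)}\sigma+\tfrac12\big(\nabla W_n(f)\cdot X\big)(x)+\tfrac12\big(\nabla W_n(g)\cdot Y\big)(y)\Big]dx. \tag{3.2}$$

*Proof of Lemma 2.8.* Put
$$\Phi(\xi,U)=(|\xi|^2+U)^{p/2},\qquad U(x,z)=W_n(f(x))+W_n(g(x+\sigma z)),$$
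$$\bar q(x,z)=\frac{v(x+\sigma z)-v(x)}\sigma .$$
Lemma 2.6 provides three facts.

- The $L^p$ norms in $x$ of $q$, $\bar q$ and $\nabla v\,z$ are $\lesssim1+|z|$.
- $\|\bar q(\cdot,z)-\nabla v\,z\|_{L^p}\lesssim R|z|^2$.
- The values of $f,g,v$ at points within distance $R+\sigma|z|$ of $x$ differ by at most $\mathfrak r(1+|z|)$. The same is true of the corresponding values of $W_n$.

Let $\tilde q(x,z)=-q(x+\sigma z,-z)$. Then $\bar q=\rho_R*\frac12(q+\tilde q)$, with convolution in $x$. Moreover, $(x,Z)\mapsto(x+\sigma Z,-Z)$ preserves the underlying measure. Apply Jensen's inequality to $\Phi(\cdot,U(x,z))$, and then move the arguments of $\phi$ and $U$ to the shifted points. By the facts above,
$$\int\phi\,\mathbb E\,\Phi(\bar q,U)\le\int\phi\,\mathbb E\,\Phi(q,U)+\mathfrak r\|\phi\|_{C^1}. \tag{3.3}$$
Replacing $(\bar q,U)$ by $(\nabla vZ,2W_n(v))$ on the left costs a similar error. This proves (2.14).

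Next use (2.13) with $\phi=1$, $X=v-f$, $Y=v-g$ and $s=C'R^{1/2}$. The potential terms in (3.2) are bounded by $\mathfrak r$, so
$$p\int\mathbb E\,Q^{p/2-1}q\cdot(\bar q-q)\ge-\mathfrak r\,b_n.$$
Uniform convexity of $|\cdot|^p$, applied to the vectors $(q,\sqrt U)$ and $(\bar q,\sqrt U)$, gives
$$\Phi(\bar q,U)\ge\Phi(q,U)+pQ^{p/2-1}q\cdot(\bar q-q)+c|\bar q-q|^p.$$
Together with (3.3) we find $\int\mathbb E|\bar q-q|^p\le\mathfrak r\,b_n$. Hence $\int\mathbb E|q-\nabla vZ|^p\le\mathfrak r\,b_n$. Since $b_n\ge1$, Hölder's inequality and the three facts give (2.15). ∎

*Proof of Proposition 2.9.* The function $e_n$ is the infimum of the functions $F_n(\cdot,a)$, $1/K\le|a|\le\lambda$, which are equi-Lipschitz for fixed $h$. It touches $F_n(\cdot,f(x))$ from below at $x$. Therefore
$$\sigma\nabla e_n=\mathbb E\big[ZQ^{p/2}\big]\quad\text{a.e.} \tag{3.4}$$

At the point $y+hV(y)$ we use the competitor $g(y)$:
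$$e_{n+1}(y+hV(y))\le\int_{\mathbb R^d}G_h\big(y+hV(y)-x\big)\,c_n(f(x),g(y))\,dx.$$
Multiply by $\phi(y+hV)\det(I+h\nabla V)$, integrate in $y$, and substitute $y=x+\sigma Z$. As $h=\sigma^2/2$, we get $\int\phi\,e_{n+1}\le\int\mathbb E[L\,Q^{p/2}]\,dx$ with
$$L=\Big[\phi(\cdot+hV)\det(I+h\nabla V)\exp\Big(-\frac\sigma2V\cdot Z-\frac h4|V|^2\Big)\Big](x+\sigma Z).$$
Taylor expansion around $x$ gives
$$L=\phi+\sigma\big(\nabla\phi-\tfrac12\phi V\big)\cdot Z+h\,\nabla^2\phi:Z\otimes Z+h\big(\tfrac14\phi V\otimes V-\nabla(\phi V)\big):(Z\otimes Z-I),$$
up to a remainder bounded by $C_V\sigma^3\|\phi\|_{C^3}(1+|Z|)^3e^{C_V\sigma|Z|}$. This remainder is controlled by (2.8). By (3.4) and an integration by parts, the first-order term contributes
$$h\int\big(\operatorname{div}(\phi V)-2\Delta\phi\big)e_n.$$
Collecting terms gives (2.16).

For $V=0$ we have $\int\mathbb E[LQ^{p/2}]=\int\phi\,\tilde e_n$ exactly. Subtracting the expansion of this identity, we obtain
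$$-\frac1h\int\phi D_n\le\int\Big[\nabla(\phi V):\Sigma_n+\tfrac14\phi V\cdot S_nV\Big]+C_V\sigma\|\phi\|_{C^3}.$$
Take for $V$ the constant unit vectors. Lemma 2.8 and (2.7) then give (2.17). ∎

*Proof of Lemma 2.10.* Let $w=\bar Q^{p/2-1}$ and split $\bar e_n=e_\nabla+e_W+e_\varepsilon$, where
$$e_\nabla=\mathbb E\big[w|\nabla vZ|^2\big],\qquad e_W=2W(v)\,\mathbb Ew,\qquad e_\varepsilon=2\varepsilon_n|v|^{-2}\,\mathbb Ew.$$
We write $\mathcal R$ for any bound of the form $\mathcal R_n(\phi)$. By (2.11) and (2.15),
$$\int\phi\,e_\varepsilon\le\mathcal R. \tag{3.5}$$

Let $P$ be an orthogonal projection of $\mathbb R^{k+1}$. Apply (2.13) with $X=-Pf$, $Y=-Pg$ and $s=\lambda\le\delta_n$. In (3.2) we have
$$\frac{(\phi Pg)(y)-(\phi Pf)(x)}\sigma=\phi(x)Pq+\frac{\phi(y)-\phi(x)}\sigma Pg(y).$$
After (2.15), the last term contributes at most $C\int|\nabla\phi||v|\bar e_n^{1-1/p}$, by Hölder's inequality. Hence
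$$\int\phi\,\mathbb E\,w\big(|P\nabla vZ|^2+Pv\cdot\nabla W_n(v)\big)\le\mathcal R. \tag{3.6}$$

For $P=I$, homogeneity turns this into
$$\int\phi\,(e_\nabla-\beta e_W-e_\varepsilon)\le\mathcal R. \tag{3.7}$$
By (2.7) and $(p-k)\beta=k$,
$$m\bar e_n-\operatorname{tr}\bar\Sigma_n=pe_\nabla-k\bar e_n=(p-k)(e_\nabla-\beta e_W-e_\varepsilon)+(p-2k)e_\varepsilon.$$
So (3.5) and (3.7) prove (2.18).

Now take $P=I-\mathsf N\otimes\mathsf N$. If $\vartheta$ is the angle between $a$ and $\mathsf N$, then
$$Pa\cdot\nabla W(a)=\big(2\cos\vartheta(1+\cos\vartheta)-2\beta\sin^2\vartheta\big)W(a).$$
For $|\hat a-\mathsf N|\le\frac12$ we have $\cos\vartheta\ge\frac78$, so this is at least $2W(a)$. The expectation in (3.6) is therefore at least $e_W-e_\varepsilon$ outside $\mathcal K_n$, and at least $-C\bar e_n$ on $\mathcal K_n$. Thus $\int\phi\,e_W\le C\int_{\mathcal K_n}\phi\,\bar e_n+\mathcal R$. Adding (3.5) and (3.7) gives (2.19). ∎

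*Proof of Lemma 2.12.* Where $\pi(a)$ lies in a fixed compact set we have $W(a)\gtrsim|a|^{-2\beta}\ge1$, and hence $|a|^{-k}\lesssim W(a)^{(p-k)/2}$. On the corresponding part of the torus,
$$|\nabla(\pi\circ v)|^k\lesssim\bar e_n,\qquad |\nabla(\pi\circ v)|^{k-1}\lesssim\lambda\,\bar e_n^{1-1/p}, \tag{3.8}$$
with constants depending on the compact set. The first inequality bounds the masses.

Let $v^s=(1-s)v_n+sv_{n+1}$ and $U_s=\{\pi(v^s)\in\operatorname{spt}\alpha\}$. The homotopy formula gives
$$\Big|\frac d{ds}J[v^s](\omega)\Big|\lesssim\|d\omega\|_\infty\int_{U_s}W(v^s)^{\frac{p-k}2}|\nabla v^s|^{k-1}|v_{n+1}-v_n|. \tag{3.9}$$
For $x\in U_s$ and $|x'-x|\le R$, the values $W(v^s(x))$ and $W(g(x'))$ differ by at most $\mathfrak r$, so they are comparable. Since $v_{n+1}-v_n=\frac12\rho_R*(u^{n+2}-g)$, estimate (2.12) yields
$$W(v^s)^{p/2-1}|v_{n+1}-v_n|^2\lesssim h\,\rho_R*D_n\quad\text{on }U_s.$$
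We also have $\int_{U_s}\big(W(v^s)^{p/2}+|\nabla v^s|^p\big)\lesssim1$. By the Cauchy–Schwarz and Young inequalities, (3.9) is $\lesssim\|d\omega\|_\infty(h\int D_n)^{1/2}$. Summation over $n$ gives the Hölder estimate. The same homotopy formula between $u^0$ and $v_0$, with $|u^0-v_0|\lesssim R^{1/2}$, gives $|J[v_0](\omega)-J[u^0](\omega)|\le\mathfrak r\|d\omega\|_\infty$.

For the second part we first prove a pointwise lower bound. Let $s_1,\dots,s_k$ be the singular values of $|v|\nabla\hat v$. Since $|\nabla vZ|\ge|v||\nabla\hat vZ|$,
$$\bar e_n\ge\mathbb E\Big(\sum_is_i^2Z_i^2+2W(v)\Big)^{p/2}.$$
The right side is convex and symmetric in $(\log s_1,\dots,\log s_k)$. It does not increase when each $s_i$ is replaced by the geometric mean. With $\operatorname{Jac}\hat v$ denoting the coarea factor, (2.2) gives
$$\bar e_n\ge c_*(2W(v))^{\frac{p-k}2}s_1\cdots s_k=c_*2^{\frac{p-k}2}|\hat v-\mathsf N|^{2(p-k)}\operatorname{Jac}\hat v. \tag{3.10}$$

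For a.e. $a\in\mathbb R^k$ the fiber $\Gamma^h_a=\{\pi\circ v=a\}$ is a smooth closed oriented submanifold. By the coarea formula there is a fixed positive function $\chi$ with $\int_{\mathbb R^k}\chi=\tau$ such that
$$\int\chi(a)\int_{\Gamma^h_a}\phi\,d\mathcal H^m\,da\le\int\phi\,\bar e_n\qquad\text{for all }\phi\ge0. \tag{3.11}$$

Let $j_\omega(a)=\int_{\Gamma^h_a}\omega$. We orient the fibers so that $\int\omega\wedge(\pi\circ v)^*\alpha'=\int j_\omega\,\alpha'$ for every compactly supported $k$-form $\alpha'$. Taking $\alpha'$ exact and integrating by parts, (3.8) shows that the total variation of $j_\omega$ on any fixed ball is $O(\lambda)$. Also $\int j_\omega\,\alpha\to J(\omega)$. By the Poincaré inequality, $j_\omega\to J(\omega)$ in $L^1_{\rm loc}(\mathbb R^k)$. Along a subsequence the convergence holds for a.e. $a$ and all $\omega$ in a countable dense set.

By (3.11) and Fatou's lemma, for a.e. $a$ a further subsequence of the $\Gamma^h_a$ has bounded mass. A weak limit of integral cycles of bounded mass is an integral cycle, by the Federer–Fleming theorem [28, §27]. Hence $J$ is an integral cycle.

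If $\omega$ belongs to the dense set and has comass at most $\phi$, then $J(\omega)\le\liminf\int_{\Gamma^h_a}\phi$ for a.e. $a$. Fatou's lemma and (3.11) give $J(\omega)\le\int\phi\,d\mu$. Thus $\|J\|\le\mu$. ∎

### 3.2 Proof of the density estimate Proposition 2.11

We write $e=\bar e_n$. For $x\in\mathcal K_n$ define the core width $\ell=\ell(x)=|v(x)|^{1+\beta}\in[1/K,\lambda]$. Note that $|v(x)|/\ell=|v(x)|^{-\beta}=\ell^{-k/p}$. Since $|\nabla v|^p\le Ce$ and $p/2>d$, Morrey's inequality gives
$$\operatorname*{osc}_{B_r(x)}v\le Cr\,\langle\sqrt e\rangle_{B_r(x)}^{2/p}. \tag{3.12}$$

*Step 1: Energy at the core scale.* We claim that for $x\in\mathcal K_n$,
$$|v(x)|\le C\ell\,\langle\sqrt e\rangle_{B_\ell(x)}^{2/p},\qquad\text{and hence}\qquad\bar\mu(B_\ell(x))\ge c\,\ell^m. \tag{3.13}$$
If $v$ oscillates by more than $|v(x)|/10$ on $B_\ell(x)$, this follows from (3.12). Otherwise $|\hat v-\mathsf N|\ge\frac3{10}$ on the ball. Then $W(v)\ge c(|v(x)|/\ell)^2$ there, and the claim follows again.

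*Step 2: The flux term.* Let
$$\mathcal M(y)=\sup_{r\le2r_1}\langle\sqrt e\rangle_{B_r(y)},\qquad \varrho(y)=|v(y)|\,\mathcal M(y)^{-2/p}.$$
Then $\mathcal M^2\ge e$, and the Hardy–Littlewood theorem gives
$$\int_{O_{r_1}}\mathcal M^2\,dy\le C\bar\mu(O_{3r_1}). \tag{3.14}$$
Let $x\in\mathcal K_n$, $\ell\le r\le r_1$ and $y\in B_r(x)$. By (3.12) and (3.13),
$$|v(y)|\le C\big(\ell\,(r/\ell)^{2d/p}+r\big)\langle\sqrt e\rangle_{B_r(x)}^{2/p}\le C_1r\,\mathcal M(y)^{2/p},$$
where we used $2d<p$. This says that $\varrho(y)\le C_1r$. Consequently
$$\frac1r\int_{B_r(x)}|v|\,e^{1-1/p}\le\Theta_r(B_r(x)),\qquad \Theta_r:=\frac\varrho r\,\mathbf 1_{\{\varrho\le C_1r\}}\,\mathcal M^2\,dy. \tag{3.15}$$
The measures $\Theta_r$ do not depend on $x$, and they are summable over the scales:
$$\int_0^\infty\Theta_r\,\frac{dr}r=C_1\mathcal M^2\,dy. \tag{3.16}$$

*Step 3: Monotonicity with errors.* Let $x\in\mathcal K_n$ and $2\ell\le r\le r_1$. Set $\phi(y)=\zeta(|y-x|/r)$ and $\xi(y)=\phi(y)(y-x)$. Since $\bar\Sigma_n\le eI$ and $\zeta'\le0$,
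$$\int\bar\Sigma_n:\nabla\xi\ge\int\phi\operatorname{tr}\bar\Sigma_n-r\,\partial_rI(x,r). \tag{3.17}$$
Each component of $\xi$ is the difference of the nonnegative functions $\xi_i+r\phi$ and $r\phi$, both at most $2r\phi$. By (2.17), the left side of (3.17) is therefore at most $Cr\nu_n(B_r(x))+\mathfrak r\,b_n$. Here the negative powers of $r\ge1/K$ are absorbed in $\mathfrak r$. Using (2.18) and (3.15), we obtain
$$r\,\partial_rI-mI\ge-C\,\Omega_r(B_r(x))-\mathfrak r\,b_n,\qquad \Omega_r:=(r+\delta_n)\nu_n+\Theta_r.$$
By (3.13), $I\ge\bar\mu(B_{r/2}(x))\ge c\,\ell^m\ge1/K$. Divide by $rI$, integrate from $2\ell$ to $r_1$, and use (3.13) at the lower endpoint. For a suitable $\eta$ this gives
$$\log^+\frac{\eta\,r_1^m}{I(x,r_1)}\le C\int_{1/K}^{r_1}\frac{\Omega_r(B_r(x))}{\bar\mu(B_{r/2}(x))}\,\frac{dr}r+\mathfrak r\,b_n. \tag{3.18}$$

*Step 4: Averaging over the center.* Any ball $B_r(y)$ is covered by $C$ balls of radius $r/4$. Each of them is contained in $B_{r/2}(x)$ for each of its points $x$. Therefore $\int_{B_r(y)}\bar\mu(B_{r/2}(x))^{-1}d\bar\mu(x)\le C$, and Fubini's theorem gives
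$$\int_O\frac{\Omega_r(B_r(x))}{\bar\mu(B_{r/2}(x))}\,d\bar\mu(x)\le C\,\Omega_r(O_{r_1}).$$
Integrate (3.18) over $O\cap\mathcal K_n$. By (3.14) and (3.16), the measures $\Theta_r$ contribute at most $C\bar\mu(O_{3r_1})$. The remaining part contributes at most $C(r_1+\delta_n\log K)\,\nu_n(O_{r_1})$. Since $\delta_n\log K\le C/\Lambda$, this proves (2.20). ∎

### 3.3 Proof of the main result Theorem 2.3

*Step 1: Compactness.* By (2.8), $\Sigma_n$ is bounded in $L^1$. Taking $V=0$ in (2.16) shows that, for smooth $\phi\ge0$, the sequence $\int\phi\,e_n-C_\phi nh$ is nonincreasing. Helly's theorem and a diagonal argument give a subsequence with $\mu^h_t\rightharpoonup\mu_t$ for all $t$.

By Lemma 2.12(1) and the Arzelà–Ascoli theorem, we may also assume that $J^h_t\rightharpoonup J_t$ for all $t$, and (2.5) holds. By (2.14), every limit of $\tau^{-1}\bar e_n\,dx$ at time $t$ is at most $\mu_t$. So Lemma 2.12(2) completes the proof of the second assertion.

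*Step 2: The limiting stress.* By Lemma 2.8, the piecewise constant interpolations of $e_n-\bar e_n$ and $\Sigma_n-\bar\Sigma_n$ tend to zero in $L^1$ of space-time. In view of (2.7), we may assume that
$$\Sigma_n\,dx\,dt\rightharpoonup\tau A\,d\mu_t\,dt,$$
where $A$ is a bounded symmetric matrix field with $A\le I$. Since $|v|\le\lambda\to0$ and $\delta_n\le\delta_0\to0$, we have $h\sum_n\mathcal R_n(\phi)\to0$. So (2.18) gives $\operatorname{tr}A\ge m$.

Now sum (2.16) over $n$, with smooth time-dependent $\phi\ge0$ and $V$. In the limit,
$$\int\phi\,d\mu_t\Big|_{t_1}^{t_2}\le\int_{t_1}^{t_2}\!\!\int\Big[\partial_t\phi+\big(\nabla(\phi V)-\nabla^2\phi\big):A+\tfrac14\phi\,V\cdot(I-A)V\Big]d\mu_t\,dt. \tag{3.19}$$
Take $\phi=1$ and optimize over multiples of $V$. This gives $|\iint A:\nabla V\,d\mu_t\,dt|\lesssim\|V\|_{L^2(d\mu_tdt)}$. Hence there is $H\in L^2(d\mu_t\,dt)$ such that, for a.e. $t$ and all smooth $\xi$,
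$$\int A:\nabla\xi\,d\mu_t=-\int H\cdot\xi\,d\mu_t. \tag{3.20}$$

*Step 3: Positive density.* Since $h\sum b_n\lesssim1$, Fatou's lemma shows that for a.e. $t$ the number $b_n$, $n=\lfloor t/h\rfloor$, stays bounded along a subsequence depending on $t$. Fix such a $t$. Along a further subsequence,
$$\bar\mu\rightharpoonup\tau\mu_t,\qquad \nu_n\rightharpoonup\nu,\qquad \bar\mu\llcorner\mathcal K_n\rightharpoonup\mu_{\rm core},\qquad \Lambda^{-1}\to\kappa\in[0,1].$$
By (2.19), $\mu_{\rm core}\ge c\,\mu_t$. For fixed $r$, the functions $I(\cdot,r)$ converge uniformly, and their limit is at most $\tau\mu_t(B_r(\cdot))$. After truncating the logarithm we can pass to the limit in (2.20):
$$\int_O\log^+\frac{\eta\,r^m}{\tau\mu_t(B_r(x))}\,d\mu_t(x)\le C\mu_t(O_{3r})+C(r+\kappa)\,\nu(O_r).$$
Let $\theta^*(x)=\limsup_{r\to0}r^{-m}\mu_t(B_r(x))$. Fatou's lemma gives
$$\int_O\log^+\frac\eta{\tau\theta^*}\,d\mu_t\le C\mu_t(\overline O)+C\kappa\,\nu(\overline O).$$
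In particular $\theta^*>0$ at $\mu_t$-a.e. point. If $\Lambda\to\infty$, then $\kappa=0$. Differentiating with respect to $\mu_t$ then gives $\theta^*\ge\eta e^{-C}/\tau$ a.e., which determines $\theta_0$.

*Step 4: Rectifiability.* Fix a time for which (3.20) and Step 3 apply. Let $x$ be a Lebesgue point of $A$ and $H$ with $\theta^*(x)>0$. Define $I(r)$ as before, with $\mu_t$ in place of $\bar\mu$. The computation (3.17), together with $A\le I$, $\operatorname{tr}A\ge m$ and (3.20), gives $rI'-mI\ge-C_xrI$ for small $r$. So $r^{-m}I(r)$ has a finite limit, which is positive because $\theta^*(x)>0$.

The blow-ups $r^{-m}\mu_t(x+r\,\cdot)$ therefore converge, along a subsequence, to a measure $\mu'\ne0$ with $\mu'(B_s)\le C_xs^m$ for all $s$. By (3.20), $A(x)\nabla\mu'=0$. Thus $\mu'$ is invariant under translations in the range of $A(x)$, and its growth forces $\operatorname{rank}A(x)\le m$. Since $A\le I$ and $\operatorname{tr}A\ge m$, the matrix $A(x)$ is the orthogonal projection onto an $m$-plane.

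Hence $\mu_t\otimes\delta_{A(x)}$ is an $m$-varifold with bounded first variation and positive density a.e. By Allard's theorem, every such varifold is rectifiable [1, 5.5], [28, §42]. In particular $A$ projects onto the tangent plane of $\mu_t$, and $H$ is the generalized mean curvature.

*Step 5: Brakke's inequality.* By (3.20), the integrand in (3.19) may be replaced by
$$\partial_t\phi+H\cdot\nabla\phi-\phi\,H\cdot V+\tfrac14\phi\,|(I-A)V|^2.$$
By approximation, all $V\in L^2(d\mu_t\,dt)$ and all nonnegative $\phi\in C^1$ are now admissible. Choosing $\phi=1$ and $V=sAH$ with $s\to\infty$ shows that $AH=0$. The choice $V=2H$ gives (2.1). ∎

### 3.4 Proof of Theorem 2.5

It suffices to identify an arbitrary limit from Theorem 2.3. By Lemma 2.12(1), $J_0=[\![\Gamma_0]\!]$. Since $\|J_0\|\le\mu_0$ and $\mu_0(\mathbb T^d)\le\mathcal H^m(\Gamma_0)$, we have $\mu_0=\mathcal H^m\llcorner\Gamma_0$.

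*Step 1: The support.* Let $\phi$ be smooth, equal to $\frac12\operatorname{dist}^2(\cdot,\Gamma_t)$ in a thin tubular neighborhood of the flow, and positive elsewhere. Consider a point of this neighborhood at distance $s$ from $\Gamma_t$, and let $\kappa_i$ be the principal curvatures in its direction. There $\partial_t\phi=-s\sum_i\kappa_i$. The Hessian of $\phi$ has the eigenvalue one $k$ times, and its other eigenvalues are $-s\kappa_i/(1-s\kappa_i)<1$; see [4]. For every orthogonal projection $A$ of rank $m$ it follows that
$$\partial_t\phi-A:\nabla^2\phi\le\sum_i\frac{s^2\kappa_i^2}{1-s\kappa_i}\le C_\Gamma\,\phi.$$
The bound by $C_\Gamma\phi$ also holds outside the neighborhood, where $\phi$ is bounded below. Inequality (3.19) with $V=0$ and Gronwall's lemma give $\int\phi\,d\mu_t=0$. So $\mu_t$ is supported in $\Gamma_t$.

*Step 2: The lower bound.* The cycle $J_t$ is supported in $\Gamma_t$. By the constancy theorem [28, §26], it is an integer multiple of each component. By (2.5) the multiplicities are continuous in time, hence equal to one. Thus $J_t=[\![\Gamma_t]\!]$ and $\mu_t\ge\mathcal H^m\llcorner\Gamma_t$.

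*Step 3: The upper bound.* For a.e. $t$ the tangent planes of $\mu_t$ are those of $\Gamma_t$. Testing (3.20) with normal fields shows that $H$ is the classical mean curvature $H_{\Gamma_t}$. By (2.1) with $\phi=1$ and by Step 2,
$$\mu_t(\mathbb T^d)\le\mathcal H^m(\Gamma_0)-\int_0^t\!\!\int_{\Gamma_s}|H_{\Gamma_s}|^2\,d\mathcal H^m\,ds=\mathcal H^m(\Gamma_t).$$
Therefore $\mu_t=\mathcal H^m\llcorner\Gamma_t$. ∎

## 4. Appendix: Construction of initial conditions

Let $\Gamma_0$ have trivial normal bundle. An orthonormal normal frame, chosen compatibly with the orientation, defines coordinates $z(x)\in\mathbb R^k$ on a tubular neighborhood $\{|z|<2r_0\}$. They satisfy $\nabla z\,\nabla z^T=I+O(|z|)$.

Let $s_*$ attain the minimum in (2.2), and put $\ell=\lambda^{1+\beta}/(2\sqrt2\,s_*)$. Define
$$u^0=\lambda\,\Pi\Big(\frac z{\ell\,\zeta(|z|/r_0)}\Big)$$
where $\zeta(|z|/r_0)>0$, and $u^0=\lambda\mathsf N$ elsewhere. This map is smooth, because $\Pi(z/s)=(2sz,|z|^2-s^2)/(|z|^2+s^2)$.

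The map $\Pi$ is conformal with factor $\frac12|\Pi-\mathsf N|^2$. For the profile $z\mapsto\lambda\Pi(z/\ell)$ on $\mathbb R^k$, all singular values of the gradient therefore equal $s_*\sqrt{2W}$. So equality holds in (3.10) when the barrier is omitted. The energy density of the profile is then a constant multiple of $\ell^{-k}(1+|z/\ell|^2)^{-p}$, with integral $\tau$.

Outside $\{|z|\le r_0/2\}$, both $\nabla u^0$ and $W(u^0)$ tend to zero uniformly. The barrier equals $\varepsilon_0\lambda^{-2}=\lambda^2$, and its contribution vanishes by Minkowski's inequality. Hence the integral in (2.4) tends to $\tau\mathcal H^m(\Gamma_0)$.

Since $|\nabla u^0|+|\nabla^2u^0|\le K$, the competitor $u^0(x)$ shows that $E_0$ exceeds this integral by at most $\mathfrak r$. Finally, for $a\in\operatorname{spt}\alpha$ the fibers $\{\pi\circ u^0=a\}=\{z=\ell a\}$ converge smoothly to $\Gamma_0$, so $J[u^0]\rightharpoonup[\![\Gamma_0]\!]$. The data are well-prepared.
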